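\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{quest}{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem{bei}{Example}

\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BC}{\mathbb C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\D}{\partial}
\newcommand{\QR}{\mathrm{QR}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Map}{\mathrm{Map}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{The space of branched covers of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

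\begin{abstract}
We extend Segal's theorem on spaces of rational functions to higher dimensions. For every $d\ge 3$ and $k\ge 0$ there is $D_0$ such that, for every closed oriented PL $d$-manifold $M$ and every $D\ge D_0$, the space of PL branched covers $M\to\BS^d$ of degree $D$ maps $k$-connectedly to the space of all continuous maps of degree $D$. In particular, in this range the homotopy groups of the mapping space are carried by quasiregular maps.
\end{abstract}

\maketitle

\section{Introduction}

Quasiregular maps are the continuous $W^{1,d}_{\mathrm{loc}}$-solutions of the inequality
\[
\Vert df\Vert^d\le K\cdot\det(df)
\]
between oriented Riemannian $d$-manifolds. They play in dimension $d$ the role of holomorphic maps between Riemann surfaces. Pankka and Souto \cite{PS} showed that this analogy extends to moduli spaces: the space $\QR_{K,D}(M,N)$ of $K$-quasiregular maps of degree $D$ between closed manifolds satisfies a version of Gromov's compactness theorem, and hence meets only finitely many components of the space $\Map_D(M,N)$ of continuous maps of degree $D$.

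Once one knows how a moduli space degenerates, the next problem is to determine its topology. In dimension two the answer is Segal's theorem \cite{Segal}: the rational maps of degree $D$ have the homotopy groups of $\Map_D(\BS^2,\BS^2)$ below dimension $D$, and a homological version holds for meromorphic functions on any closed Riemann surface. Our main result is the corresponding statement in higher dimensions. Informally, it says the following:

\begin{quote}
{\em In a range of dimensions which tends to infinity with the degree, the space of piecewise linear quasiregular maps $M\to\BS^d$ has the homotopy type of the space of all continuous maps.}
\end{quote}

To make this precise, call a PL map between oriented PL $d$-manifolds {\em positive} if, for some triangulation, it is an orientation preserving embedding on each $d$-simplex. Between closed connected manifolds, the positive maps are the orientation preserving PL branched covers, or equivalently the non-constant PL quasiregular maps. As is customary in PL topology, the space $\Br(M,N)$ of positive maps is a simplicial set. Its $n$-simplices are the PL maps $\Delta^n\times M\to N$ which are positive on each $\{p\}\times M$. We write $\Br_D(M,N)$ for the part of degree $D$. Recall that a map is {\em $k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

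\begin{sat}\label{main}
For all $d\ge 3$ and $k\ge 0$ there is $D_0=D_0(d,k)$ with the following property. If $M$ is a closed, connected and oriented PL $d$-manifold and $D\ge D_0$, then the natural map
\[
\Br_D(M,\BS^d)\to\Map_D(M,\BS^d)
\]
is $k$-connected.
\end{sat}

Some comments are in order.
\smallskip

\noindent{\bf 1.} The bound $D_0$ does not depend on $M$. Some bound is needed even for $k=0$: by Berstein and Edmonds \cite{BE1}, a branched cover from the $d$-torus to $\BS^d$ has degree at least $d$.
\smallskip

\noindent{\bf 2.} The earlier results in dimension $d\ge3$ that we know of concern a single branched cover, or the relation between two of them. Alexander \cite{Alexander} proved that $\Br_D(M,\BS^d)$ is non-empty for some $D$ depending on $M$; see \cite{BZ} for topological manifolds. Degree $3$ suffices for $d=3$, see \cite{BE2,Edmonds}, and degree $4$ suffices for $d=4$ by Piergallini \cite{Piergallini}. For $d=3$, simple covers are related by moves \cite{Piergallini,BP}. The closest result in all dimensions is due to Pankka and Wu \cite{PW}, who extended Rickman's deformation theory \cite{Rickman-Acta} to show that shellable cubical Alexander maps $\BS^d\to\BS^d$ of equal degree are homotopic through quasiregular maps.
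\smallskip

\noindent{\bf 3.} Statements of this kind are known for instantons \cite{AJ,Taubes,BHMM} and for holomorphic spheres in certain varieties, see \cite{CJS}. As in those theories, we first prove a stable theorem, in which one may add any number of bubbles, and then a stability theorem. There is however no elliptic equation here, and no divisors. Their place is taken by cutting and pasting, by the Alexander trick, and by the method of flexible sheaves of Gromov \cite{Gromov}, which for PL immersions goes back to Haefliger and Po\'enaru \cite{HP}.
\smallskip

\noindent{\bf 4.} Theorem \ref{main} applies to all PL branched covers, with no restriction on their singularities. It does not determine the homotopy type of the space of all quasiregular maps, whose branch sets can be wild, and it gives no control on $K$.
\medskip

We turn to some consequences.

\subsection*{Families of quasiregular maps}
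The surjectivity part of Theorem \ref{main} passes to the spaces considered in \cite{PS}, with the topology of uniform convergence.

\begin{kor}\label{kor-qr}
Let $M$ be a closed, connected and oriented Riemannian manifold of dimension $d\ge3$, and let $D\ge D_0(d,k)$. Then, for $K$ large enough and a suitable base point,
\[
\pi_i(\QR_{K,D}(M,\BS^d))\to\pi_i(\Map_D(M,\BS^d))
\]
is surjective for all $i\le k$.
\end{kor}

\begin{bei}
Since $\BS^3$ is a group, $\Map_D(\BS^3,\BS^3)\simeq\BS^3\times\Omega^3_0\BS^3$. Hence, for $i\ge1$ and $D$ large,
\[
\pi_i(\Br_D(\BS^3,\BS^3))\cong\pi_i(\BS^3)\oplus\pi_{i+3}(\BS^3).
\]
\end{bei}

We also obtain Alexander's theorem for bundles.

\begin{kor}\label{kor-bundle}
Let $E$ be an oriented PL bundle, with closed connected fibres of dimension $d\ge3$, over a compact polyhedron of dimension at most $k$. Every map $E\to\BS^d$ which has degree $D\ge D_0(d,k)$ on the fibres is homotopic to a PL map which is a branched cover on every fibre.
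\end{kor}

\subsection*{Manifolds with boundary}
The local fact behind Theorem \ref{main} is that the space of germs of branched covers is contractible (Theorem \ref{germs}). Thus, in contrast with immersions, branched covers carry no tangential information at all. For domains with boundary this gives an $h$-principle with an arbitrary target and no condition on the degree.

\begin{sat}\label{open}
Let $M$ and $N$ be connected oriented PL manifolds of dimension $d\ge3$, where $M$ is compact with $\D M\ne\emptyset$ and $\D N=\emptyset$. Then $\Br(M,N)\to\Map(M,N)$ is a weak homotopy equivalence.
\end{sat}

We have made no attempt to optimize $D_0$, and our arguments use the PL structure throughout. This leaves two questions.

\begin{quest}
Can one take $D_0(d,k)=d+k$?
\end{quest}

\begin{quest}
Does Theorem \ref{main} hold for $\bigcup_K\QR_{K,D}(M,\BS^d)$ with the topology of uniform convergence?
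\end{quest}

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects the basic operations on branched covers. In Section \ref{sec:germs} we prove that the space of germs is contractible and deduce Theorem \ref{open}. In Section \ref{sec:stable} we show that every family of maps to $\BS^d$ becomes homotopic to a family of branched covers once enough bubbles are added. In Section \ref{sec:remove} we remove a bubble from any family whose degree is large compared with its local degrees, and in Section \ref{sec:local} we show that the local degrees can always be made small. Theorem \ref{main} and its corollaries are proved in Section \ref{sec:proof}.

\section{Preliminaries on branched covers}\label{sec:prelim}

\subsection*{Notation}
From now on all spaces and maps are PL, and all manifolds are oriented. Unless stated otherwise they have dimension $d\ge3$. We identify $\BR^d$ with $\BS^d\setminus\{\infty\}$. We use freely general position, regular neighborhoods, Newman's theorem that the closed complement of a $d$-ball in $\BS^d$ is a ball \cite{RS}, and isotopy extension with parameters \cite{Hudson}.

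A {\em family} over a compact polyhedron $P$ is a map $F:P\times M\to N$. We write $F_p=F(p,\cdot)$ and $\bar F(p,x)=(p,F_p(x))$. The family is {\em positive} if every $F_p$ is, and {\em constant} on a subset of $M$ if there it does not depend on $p$. A {\em deformation} is a homotopy through positive families. A deformation over a subpolyhedron $Q\subset P$ extends over $P$, because $P\times[0,1]$ retracts to $P\times\{0\}\cup Q\times[0,1]$. When convenient we embed $P$ in $\BR^n$, where $n=2\dim P+1$, and extend $F$ to a neighborhood of $P$ by a retraction. A {\em sheet} over a subset of the target is a subset of the domain which is mapped homeomorphically onto it.

\subsection*{Basic facts}
The first fact is standard; see \cite[Chapters I and II]{Rickman-book}. A {\em normal domain} over an open set is a relatively compact component of its preimage.

\begin{itemize}
\item[(B1)] {\em Positive maps are discrete and open, and their branch sets have codimension at least $2$. In a family, the local degree is upper semicontinuous in $(p,x)$. Under a proper positive map of degree $D$, the preimage of a segment is the union of $D$ lifts. A point of local degree $e$, or a normal domain of degree $e$ over a convex set, meets at most $e$ of them.}
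\end{itemize}

The next two facts follow at once from piecewise linearity.

\begin{itemize}
\item[(B2)] {\em Suppose that $\bar F$ is linear, in charts, on the simplices of a triangulation of $P\times M$. Near an interior point of a simplex $\Delta$, it intertwines the translations parallel to $\Delta$ with those parallel to $\bar F(\Delta)$.}
\item[(B3)] {\em On a compact set, the differentials $dF_p$ of a positive family take finitely many values. Hence the family stays positive if the images of the vertices of a triangulation are moved slightly. Likewise, there is $\epsilon>0$ such that $x\mapsto F_{\rho(x)}(x)$ is positive wherever $\Vert d\rho\Vert\le\epsilon$.}
\end{itemize}

Let $W$ and $B$ be balls of dimension at least $2$. A {\em filling} of a positive map $b:\D W\to\D B$ is a positive map $W\to B$ extending $b$. The following is the Alexander trick.

\begin{itemize}
\item[(B4)] {\em The space of fillings of $b$ is contractible.}
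\end{itemize}

Indeed, a family of fillings over $\D\Delta^n$ defines, together with $b$, a map $\D(\Delta^n\times W)\to\D(\Delta^n\times B)$. Its cone, with apexes over the barycenter of $\Delta^n$, commutes with the projections to $\Delta^n$ and is a family of fillings.

We also need Alexander's construction \cite{Alexander} in the following form.

\begin{lem}\label{extend}
\begin{enumerate}
\item If $W_0\subset W$ are compact $d$-manifolds, then every positive map $W_0\to\BS^d$ extends to a positive map $W\to\BS^d$.
\item Let $W$ be a ball, $f:W\to\BR^d$ positive, and $X\supset f(W)$ a cube. Then $f$ extends to a filling $W^+\to B$, where $W^+\supset W$ and $B\supset X$ are balls and $B\subset\BR^d$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), choose an extension $f$ which embeds each $d$-simplex of a triangulation. On each simplex $\Delta$ on which $f$ reverses orientation, replace $f$ by a homeomorphism onto the closure of $\BS^d\setminus f(\Delta)$ with the same boundary values.

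For (2), extend $f$ to the sphere $W\cup\mathrm{cone}(\D W)$ by coning to a generic point $c\in\BR^d\setminus X$, and make the same replacements. The apex is the only preimage of $c$. Remove a small open star of $c$ and its preimage, and embed the remaining ball of the target in $\BR^d$ by a map which is the identity on $X$.
\end{proof}

\subsection*{Bubbles and fingers}
Suppose that two locally flat $(d-1)$-disks $A$ and $A'$ in the domain of a positive map are sheets over the same disk. An orientation of that disk determines a positive side of each. To {\em cross-glue} along them means to cut along both, and to glue the positive side of each to the negative side of the other. The map descends to the new space, and it is still positive since no $d$-simplex has changed.

If $f:M\to\BS^d$ embeds $A$, we can cross-glue $f$ with the identity of $\BS^d$ along $A$ and $f(A)$. The new domain is $M\#\BS^d$, which we identify with $M$ by a homeomorphism that is the identity away from $A$. We say that we have added a {\em bubble} with {\em slit} $A$. This raises the degree by one. Bubbles are the simple covers of \cite{Rickman-Acta,PW}. Moving or shrinking the slit by an isotopy gives a deformation.

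\begin{lem}\label{finger}
Suppose that $A$ and $A'$ meet exactly in a $(d-2)$-disk in their boundaries, and that $A\cup A'$ is a locally flat disk. Then cross-gluing along $A$ and $A'$ is realized by a deformation supported near $A\cup A'$, whose intermediate maps are the cross-gluings along growing subdisks. The same holds for families in which $A$ and $A'$ move by an ambient isotopy.
\end{lem}
\begin{proof}
Choose coordinates $(s,z,h)\in\BR\times\BR^{d-2}\times\BR$ in which $A\cup A'$ is $\{|s|+|z|_\infty\le1,\ h=0\}$ and points with the same image differ by the sign of $s$. At time $t$ cross-glue along the parts with $|s|\le t$. We have to see that the resulting domains form a trivial bundle over $[0,1]$. They do not depend on the map, so we may take it to be the standard double cover of $\BR^d$ branched along $\{s=h=0\}$. The domain at time $t$ is then the double cover branched along the graph $\{s=\min(t,\max(0,1-|z|_\infty)),\ h=0\}$. These graphs are related by an isotopy supported near the image of $A$, and its lift is the desired trivialization.
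\end{proof}

We call this deformation a {\em finger move}. In a family it can be {\em cut off}, that is, stopped at a time depending on $p$.

Let $x\ne x'$ be unbranched points with the same image $y$. A {\em link} between them is an arc starting at $y$ whose lifts from $x$ and $x'$ are unbranched until they arrive, transversally, at a common generic point of the branch set. Thickening the arc to a thin $(d-1)$-dimensional band gives disks as in Lemma \ref{finger}. The corresponding finger move drags a piece of branch set of local degree $2$ to $y$, where its monodromy is the transposition of $x$ and $x'$. If $x$ and $x'$ lie in unbranched sheets over a disk which has $y$ on its boundary and is otherwise disjoint from the arc, we can continue the move across that disk.

\begin{itemize}
\item[(B5)] {\em Let $f$ be positive and proper over a simply connected open set $U$ with connected preimage, and let $y\in U$ be a regular value. Then the graph on $f^{-1}(y)$ whose edges are the links in $U$ is connected. If the monodromy group is the full symmetric group and $f$ has a generic branch point of local degree $2$, then any two points of $f^{-1}(y)$ are linked.}
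\end{itemize}

This holds because the monodromy is transitive and is generated by meridians of generic branch values. Since $d\ge3$, finitely many links can be taken disjoint except at $y$. Their lifts can also be made to avoid any graph which misses $f^{-1}(y)$ and meets the branch set in finitely many points. Joining sheets along a tree and then coning, as in the next proof, is also used in \cite{BZ}.

\begin{lem}\label{connected}
Let $f:O\to\BS^d$ be a positive embedding of a ball. Every positive map $\psi:O\to\BS^d$ which agrees with $f$ near $\D O$ can be deformed, relative to a neighborhood of $\D O$, to $f$ with some number of bubbles added along disjoint slits.
\end{lem}
\begin{proof}
Let $B$ be the closure of $\BS^d\setminus f(O)$. Extend $\psi$ to the sphere $O\cup B$ by the identity of $B$. It suffices to show that any two such maps of the same degree $D$ can be deformed into each other relative to a neighborhood of the sheet $B$.

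Over a ball slightly larger than $B$, the distinguished sheet is a component of the preimage. Postcomposing the other components with an isotopy of this ball, we remove all branch values from $B$. The preimage of $\inte f(O)$ is now connected. By (B5), finger moves along the links of a spanning tree make the monodromy the full symmetric group, and then any two sheets are linked. Let $B'$ be the union of $B$ and a small adjacent half-ball without branch values. Drag into this half-ball $D-1$ fingers in standard position, joining the distinguished sheet to each of the others.

The preimage of $B'$ is now a ball, and up to a homeomorphism which is the identity near the sheet $B$, the map on it depends only on $D$. Such a homeomorphism extends to the sphere and is isotopic to the identity relative to a neighborhood of $B$. So we may assume that the two maps agree over $B'$. What remains are two fillings of the same boundary map, and (B4) applies.
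\end{proof}

\section{The space of germs}\label{sec:germs}

Fix a target $N$ without boundary. For a compact polyhedron $X$ in the interior of $M$, let $\CG(X)$ be the simplicial set of germs along $X$ of positive families.

\begin{lem}\label{flexible}
If $X_0\subset X$ and $\dim(X\setminus X_0)<d$, then $\CG(X)\to\CG(X_0)$ is a Kan fibration. If $\Delta$ is a simplex and $v\in\Delta$, then $\CG(\Delta)\to\CG(v)$ is a weak equivalence.
\end{lem}
\begin{proof}
For the second claim, precompose with an isotopy which is fixed near $v$ and shrinks $\Delta$, within itself, into a small neighborhood of $v$.

For the first we use the usual wiggling argument \cite{Gromov,EM}. Germs can be glued, so we may assume that $X$ is a simplex of dimension $0<j<d$ and $X_0=\D X$. Let $F_p$ be a positive family near $X$, and $\beta_{p,t}$ a deformation of it near $\D X$. Where $\beta$ is defined, choose coordinates $(z,s,r)\in\BS^{j-1}\times[-1,1]\times[-1,1]^{d-j}$ in which $X=\{s\ge0,\ r=0\}$. Let $\theta(s)\in[0,1]$ be $1$ for $s\le\frac12$ and $0$ for $s\ge\frac34$. By (B3), for small $\epsilon>0$ the maps $x\mapsto\beta_{p,\min(t,\epsilon\theta(x))}(x)$ are positive.

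Let $w(s)\in[0,\frac12]$ be a sawtooth function supported in $(\frac18,\frac38)$, and let $\Gamma$ be its graph in the $(s,r_1)$-plane. If $w$ has enough teeth, there is a function $\tau(s,r_1)\in[0,1]$ which is $1$ for $s\le\frac18$, is $0$ for $s\ge\frac38$, and has arbitrarily small gradient near $\Gamma$: let it drop a little along each tooth. Let $h_t$ be the shear which adds $\min(w(s),t/\epsilon)$ to $r_1$, put $\tau'=\max(\epsilon\theta,\tau)$, and set
\[
F_{p,t}(x)=\beta_{p,\min(t,\tau'(x'))}(x'),\qquad x'=h_t(x).
\]
For $t\le\epsilon$ we have $\min(t,\tau')=\min(t,\epsilon\theta)$, so this map is positive. For $t\ge\epsilon$ the shear takes $X$ to $\BS^{j-1}\times\Gamma$, so the map is positive near $X$ by (B3). It equals $\beta_{p,t}$ near $\D X$, and it equals $F_p$ for $t=0$ and for $s\ge\frac34$.
\end{proof}

Induction over the simplices and the five lemma give the following standard consequence.

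\begin{itemize}
\item[(C)] {\em Suppose that we have a space $Z$ and maps $\CG(X)\to\Map(X,Z)$, compatible with restriction, which are weak equivalences when $X$ is a point. If $\dim(X\setminus X_0)<d$, then they induce weak equivalences from the fibres of $\CG(X)\to\CG(X_0)$ to those of $\Map(X,Z)\to\Map(X_0,Z)$.}
\end{itemize}

\subsection*{Grafting}
In codimension zero there is no room to wiggle. The next lemma replaces Lemma \ref{flexible} in that case. The price is a modification of the initial map, and the point is that this modification does not depend on the parameter. Put
\[
Z=[-1,1]^{d-1},\qquad W=Z\times[-1,0],\qquad T=Z\times\{0\},
\]
and let the target be $\BR^d$ or $\BS^d$.

\begin{lem}\label{graft}
Let $f$ be positive near $W$. Let $\beta_{p,t}$, for $(p,t)\in P\times[0,1]$, be a positive family of germs along $T$, equal to $f$ near $\D T$ and for $t=0$. Then there are a positive map $f'$ near $W$ which agrees with $f$ near $T$, a positive family $F_{p,t}$ near $W$, and a function $\tau(p,t)\in[0,1]$ with $\tau(p,0)=0$ and $\tau(p,1)=1$, such that
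\begin{enumerate}
\item $F_{p,0}=f'$,
\item $F_{p,t}=f'$ near the closure of $\D W\setminus T$, and
\item $F_{p,t}=\beta_{p,\tau(p,t)}$ near $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Represent $\beta$ on a slab $W'=Z\times[-\eta,\eta]$, so thin that $\beta=f$ near $(Z\setminus\inte Z_0)\times[-\eta,\eta]$ for some cube $Z_0\subset\inte Z$. Let $\theta:[-\eta,\eta]\to[0,1]$ be $1$ near $0$ and $0$ near $\pm\eta$. For $q,q_0\in P\times[0,1]\subset\BR^{n+1}$, let $\rho(q,h)$ be the coordinatewise truncation of $q$ to the cube of radius $\epsilon\theta(h)$ about $q_0$. By (B3) there is $\epsilon>0$, independent of $q_0$, such that
\[
\psi_q(z,h)=\beta_{\rho(q,h)}(z,h)
\]
is a positive family on $W'$. It is constant near $\D W'$, and $\psi_q=\beta_q$ near $T$ if $|q-q_0|_\infty\le\epsilon$. Shrinking the cubes deforms it, relative to a neighborhood of $\D W'$, to the constant family $\beta_{q_0}$.

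Using a fine partition of unity on $P$, choose functions $0=\tau_0\le\tau_1\le\dots\le\tau_r=1$ on $P$, and a compact neighborhood $U_i$ of the support of each $\tau_i-\tau_{i-1}$, so that the set
\[
\{(p,t):p\in U_i,\ \tau_{i-1}(p)\le t\le\tau_i(p)\}
\]
lies within $\epsilon$ of a point $q_i$. Suppose inductively that the lemma holds with $\tau(p,1)=\tau_{i-1}(p)$. Write $F_p=F_{p,1}$, and let $\psi$ be the family above for $q_0=q_i$.

Choose $\delta\in(0,\eta/2)$ so small that $F_p=\psi_{p,\tau_{i-1}(p)}$ on $Z\times[-2\delta,\delta]$ for $p\in U_i$, and that all maps constructed so far equal $f$ on the part of this slab over $Z\setminus Z_0$. Let $A_0\subset A_1$ be disks in $Z\times\{-\delta\}$ which meet its boundary in a $(d-2)$-disk and coincide near the boundary, such that $A_0$ misses $Z_0\times\{-\delta\}$ while $A_1$ contains it in its interior. Cross-glue all the maps constructed so far with a copy of $(W',\beta_{q_i})$ along $A_0$. The new domain is a boundary connected sum of two balls. We identify it with $W$ by a homeomorphism which is the identity away from $A_0$. This changes $f'$, but (1)--(3) still hold. Now continue the deformation in three steps.

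First deform the map on $W'$ to $\psi_{p,\tau_{i-1}(p)}$. For $p\in U_i$ the maps on $W$ and on $W'$ then agree on $Z\times[-2\delta,0]$.

Next choose an isotopy $j_s$, supported in $\inte Z\times(-2\delta,0)$, with $j_1(A_0)=A_1$. Precompose both maps with $j_s$, keeping them cross-glued along $A_0$. Cut this off so that $s$ reaches $1$ on the support of $\tau_i-\tau_{i-1}$ and stays $0$ outside $U_i$. When $s=1$, the result is the cross-gluing of the two maps along $A_1$.

For such $p$, the part $Z_0\times[-\delta,\delta]$ of the first domain and the part $Z_0\times[-\eta,-\delta]$ of $W'$ fit together to form a column on which the map is $\psi_{p,\tau_{i-1}(p)}$. The family $\psi$ is constant near the sides and the bottom of this column. So we can deform the map there through $\psi_{p,t}$, for $\tau_{i-1}(p)\le t\le\tau_i(p)$, and leave it alone elsewhere.

This completes the induction. The maps are constant near the part of $\D W$ that we have modified, so Lemma \ref{extend} extends them slightly beyond it.
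\end{proof}

Let $\CF$ be the simplicial set of germs at $0\in\BR^d$ of positive maps to $\BR^d$.

\begin{sat}\label{germs}
The space $\CF$ is weakly contractible.
\end{sat}
\begin{proof}
A positive map $f$ from an open subset of $\BR^d$ to $\BR^d$ has a {\em Gauss map} to $\CF$, which sends $x$ to the germ of $v\mapsto f(x+v)-f(x)$. This defines maps $\CG(X)\to\Map(X,\CF)$ to which (C) applies. The Gauss map of the identity is constant.

Let $i\le d-1$. By (C), every map $\BS^i\to\CF$ is homotopic to the Gauss map of a germ along the standard sphere $\BS^i\subset\BR^d$. By Lemma \ref{extend}, this germ extends to a positive map from a large ball to $\BS^d$, and we may assume that $\infty$ is a regular value. The Gauss map extends to the complement of the finite set of poles. If $i\le d-2$, then $\BS^i$ is null-homotopic in this complement. Thus $\CF$ is $(d-2)$-connected, and in particular simply connected.

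Any two germs of positive embeddings $(\BR^d,0)\to(\BS^d,\infty)$ are isotopic. So the small spheres around unbranched poles all define the same class $\zeta\in\pi_{d-1}(\CF)$, and the class of our germ along $\BS^{d-1}$ is $\zeta$ times the number of enclosed poles. The identity with one bubble added has exactly one pole. Hence $\zeta=0$ and $\pi_{d-1}(\CF)=0$.

Now let $\alpha\in\pi_i(\CF)$ with $i\ge d$, and let $I$ be a cube of dimension $i-d+1$. By (C), $\alpha$ is represented by the Gauss map $I\times T\to\CF$ of a family $\beta_q$ of germs along $T$ which is the identity near $\D T$ and for $q\in\D I$. Regard the last coordinate of $I$ as time and apply Lemma \ref{graft}. We get a positive family $F_q$ near $W$ whose germs along $T$ still represent $\alpha$, and $F_q=f'$ near $\D W$ for $q\in\D I$.

Consider two maps $\gamma,\gamma':\D(I\times W)\to\CF$. On $\D I\times W$ both are the Gauss map of $F$. On $I\times\D W$, let $\gamma$ be the Gauss map of $F$ and $\gamma'$ that of $f'$. They differ only on $I\times T$, and their difference is $\pm\alpha$. The map $\gamma$ extends over $I\times W$, so it remains to show that $\gamma'$ is null-homotopic.

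By Lemma \ref{extend}, extend $f'$ from a neighborhood of $W$ to a filling $W^+\to B$, where $B$ contains the images of all $F_q$. For $q\in\D I$, extend $F_q$ by the same map. These are fillings of one boundary map, so by (B4) they extend to a family $F^+$ of fillings over $I$. Enlarge $W^+$ by a product collar, so that $F^+$ is constant near $\D W^+$. The Gauss map of the constant family on $I\times(W^+\setminus\inte W)$ gives a homotopy from $\gamma'$ to the restriction to $\D(I\times W^+)$ of the Gauss map of $F^+$. This restriction is null-homotopic, and hence $\alpha=0$.
\end{proof}

\begin{kor}\label{spine}
For any $N$, the maps $\CG(X)\to\Map(X,N)$ satisfy the hypothesis, and hence the conclusion, of \emph{(C)}.
\end{kor}
\begin{proof}
Under the evaluation $\CG(v)\to N$, the preimage of every open subset homeomorphic to $\BR^d$ is weakly contractible by Theorem \ref{germs}. These subsets form a basis of the topology, so evaluation is a weak equivalence, by induction over the skeleta of a fine triangulation of the parameter space.
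\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
The manifold $M$ is a regular neighborhood of a polyhedron $X\subset\inte M$ of dimension less than $d$. Shrinking $M$ towards $X$ by an isotopy of embeddings shows that $\Br(M,N)\to\CG(X)$ is a weak equivalence. Now apply Corollary \ref{spine}.
\end{proof}

\section{Adding bubbles}\label{sec:stable}

Let $M$ be closed and connected. A {\em triple germ} is a positive germ equivalent to the product of the identity of $\BR^{d-2}$ with the cone on the $3$-fold cover of the circle. Fix distinct points $x_1,\dots,x_m\in M$, the {\em marks}, with $m\ge1$, and a triple germ into $\BS^d$ at each of them. A family of maps $M\to\BS^d$ is {\em marked} if it is constant near the marks and has these germs there.

If $F$ is marked, let $\sigma F$ be obtained by adding a bubble along a small unbranched slit near $x_1$, where $F$ is constant. Any two such slits are isotopic. So $\sigma F$ is well defined up to homotopy, and up to deformation if $F$ is positive. On the space of all marked maps $\sigma$ is a homotopy equivalence, because it adds a map of degree $1$ in a ball, which can be cancelled by one of degree $-1$.

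\begin{prop}\label{stable}
Let $F$ be a marked family over $P$ which is positive over a subpolyhedron $Q$. For some $r\ge0$, the family $\sigma^rF$ is homotopic, relative to $Q$ and through marked families, to a positive family.
\end{prop}
\begin{proof}
We may assume that $F$ is positive over a neighborhood of $Q$. Near $x_1$, choose a ball $O=[-2,2]^{d-1}\times[-2,0]$ on a neighborhood of which $F$ is a constant embedding $f$. It contains the box $W$ of Lemma \ref{graft}, with $T\subset\D O$. Let $X_0$ consist of the marks and the closure of $\D O\setminus T$.

Starting from $T$, collapse $M\setminus\inte O$ to a polyhedron $X\supset X_0$ of dimension less than $d$. By Corollary \ref{spine}, a homotopy relative to $Q$ and to a neighborhood of $X_0$ makes $F$ positive near $X$. There is an isotopy of $M$, fixed near $X_0$, which takes $M\setminus\inte O$ into any given neighborhood of $X$. Precompose with it, cutting it off near $Q$. Now $F$ is positive near $M\setminus\inte O$. Since only the values on $T$ have changed on $\D O$, we can choose these homotopies on $O$ so that $F=f$ near the closure of $O\setminus W$ throughout.

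Let $\beta_p$ be the germ of $F_p$ along $T$. The horizontal slices of $F|_W$ form a homotopy from $f|_T$ to $\beta_p|_T$, relative to $\D T$ and to $Q$, once the fixed side walls of $W$ are absorbed in a collar of $\D T$. By Corollary \ref{spine}, its relative homotopy class contains a deformation $\beta_{p,t}$ from $f$ to $\beta_p$ which equals $f$ near $\D T$ and over $Q$.

Let $f'$ and $F_{p,t}$ be given by Lemma \ref{graft}. By Lemma \ref{extend}, extend $f'$ to a positive map $\psi:O\to\BS^d$ equal to $f$ near $\D O$. The family $G$ which is $F_p$ outside $O$, $\psi$ on $O\setminus W$, and $F_{p,1}$ on $W$ is positive.

Let $F^\psi$ be the original family with $f$ replaced by $\psi$ on $O$. Letting $t$ decrease, and inserting the remaining part of the homotopy $\beta$ in a collar of $T$, we see that $G$ is homotopic to $F^\psi$. Over $Q$ this homotopy is the deformation $F_{p,t}$. By Lemma \ref{connected}, a deformation of $\psi$ turns $F^\psi$ into the original family with some number $r$ of bubbles added. The total homotopy is a deformation over $Q$. Extending that deformation to a deformation of $G$ over $P$, we obtain a homotopy relative to $Q$.
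\end{proof}

\section{Removing a bubble}\label{sec:remove}

In this section we prove two propositions by one argument. We call a map $\BS^{d-1}\to\BS^{d-1}$ {\em standard} if it is the identity with bubbles added along disjoint slits. A point is {\em totally ramified} if its local degree equals the degree of the map. In both propositions $C\ge3$, the parameter space has dimension at most $k$, and $D_1$ depends only on $d$, $k$, $m$ and $C$.

\begin{prop}\label{remove}
Let $F$ be a marked positive family $M\to\BS^d$ of degree $D\ge D_1$ with local degrees at most $C$. Then $F$ can be deformed, through marked families with local degrees at most $2C+1$, to $\sigma F'$ for a marked positive family $F'$. If $F=\sigma G$ over a subpolyhedron $Q$, then we can also arrange that $F'|_Q$ can be deformed to $G$ through marked families.
\end{prop}

\begin{prop}\label{remove-ball}
Let $F$ be a family of fillings, with local degrees at most $C$, of a standard map of degree $D\ge D_1$. Then $F$ can be deformed to a constant family through fillings without totally ramified points.
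\end{prop}

The idea is as follows. A bubble consists of a sheet over the upper hemisphere and a sheet over the lower one, joined along a disk. We will have the upper sheet from the start. We obtain the lower one by pushing all the branching that obstructs it upwards, along the lifts of vertical lines. This is possible if none of these lifts runs into the upper sheet. In general position most lifts of a vertical line are harmless, and we use finger moves to divert the relevant lifts into harmless ones.

\subsection*{General position}
Call a branch point of $F_p$ {\em stable} if, near it and up to translations depending on the parameter, the family is constant and equivalent to the product of the identity of $\BR^{d-2}$ with a planar map. A link ending at a stable branch point can be continued to all nearby parameters, changing the arc only near its end.

\begin{lem}\label{tilt}
Let $F$ be a positive family on a compact manifold. After an arbitrarily small deformation, which is trivial wherever $F$ is locally independent of $p$, the unstable branch points of each $F_p$ lie in a polyhedron of dimension at most $d-3$.
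\end{lem}
\begin{proof}
Extend $F$ to a neighborhood $U$ of $P$ in $\BR^n$. Triangulate $M$, and subdivide the sets $U\times\Delta$, for the simplices $\Delta$ of $M$, so that $F$ is linear on simplices. Replace $F_p(x)$ by $F_{p+\phi(x)}(x)$, where $\phi:M\to\BR^n$ is linear on simplices and has small generic values at the vertices. By (B3) this is reached by a deformation. For every simplex $\Delta'$ of $U\times\Delta$, the graph of $d\phi|_\Delta$ is in general position with respect to the tangent space of $\Delta'$. So, for every $p$, the simplices of codimension at least $3$ in $U\times M$ meet the graph of $p+\phi$ in dimension at most $d-3$. Those of codimension $2$ are transverse to it, and by (B2) they give stable points.
\end{proof}

After applying this lemma we only use links which end at stable points. Fact (B5) remains true for them.

\begin{lem}\label{select}
Suppose that for each $p\in P$, and each finite union of lifted links of $F_p$, we can choose a finite system of links of $F_p$ whose lifts avoid this union, together with a neighborhood of $p$ to which it continues. Then there are finitely many compact polyhedra $U_\alpha$ whose interiors cover $P$, each lying in the neighborhood of one chosen system, such that for $\alpha\ne\beta$ the lifts of the two systems are disjoint over $U_\alpha\cap U_\beta$.
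\end{lem}
\begin{proof}
We show by induction on $j$ that a $j$-dimensional subpolyhedron can be covered in this way while also avoiding finitely many given systems over compact sets. Disjointness is an open condition. So in a fine triangulation each closed $j$-simplex has a compact neighborhood carrying a system which avoids the given ones. Add these systems to the given ones, and cover the $(j-1)$-skeleton by induction. The uncovered parts of the $j$-simplices are disjoint compact sets. Restrict their systems to disjoint neighborhoods of them.
\end{proof}

Write the points of $\BR^d$ as $(y,h)\in\BR^{d-1}\times\BR$. We call $h$ the {\em height}, and the lines on which $y$ is constant {\em vertical}.

\begin{lem}\label{lines}
Let $F$ be a positive family on a compact manifold, $X$ a compact set in a chart $\BR^d$ of the target, $\Xi\subset P\times M$ compact, and $\Omega$ a neighborhood of $\Xi$. There is an arbitrarily small deformation, supported near $F^{-1}(X)$ and off $\Xi$, after which the following holds. For each $p$ and each vertical line $\ell$, the number of branch points of $F_p$ over $X\cap\ell$ and outside $\Omega$ is bounded in terms of $d$ and $\dim P$.
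\end{lem}
\begin{proof}
Take a fine triangulation of $P\times M$ for which $F$ is linear on simplices and the projection to $P$ is simplicial. Move generically the images of the vertices of all simplices near $F^{-1}(X)\setminus\Omega$. The branch points in question lie in open simplices all of whose vertices have been moved, and whose fibres over $P$ have dimension at most $d-2$. Generically the map $(p,x)\mapsto(p,y(F_p(x)))$ is injective on each such simplex. We have to bound the number of these simplices whose images can have a common point.

Put $j=\dim P+d$. By the sunflower lemma \cite{ER}, any sufficiently large collection of them, of a size depending only on $j$, contains $j$ simplices each of which has a vertex belonging to none of the other $j-1$. A common image point of these is a solution of $j(d-1)$ equations in at most $\dim P+(d-1)+j(d-2)<j(d-1)$ unknowns. The equations are submersive in the positions of the private vertices, since these have positive barycentric weight. By Sard's theorem there is generically no solution.
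\end{proof}

\subsection*{The model}
Let the target $N$ be the box $[-5,5]^d$ in the case of Proposition \ref{remove-ball}. In the case of Proposition \ref{remove}, let it be $\BS^d$, seen as the double of $[-10,10]^d$, with coordinates referring to the first copy. Let $N_+$, $N_-$ and $H$ be the parts of $N$ where $h\ge0$, $h\le0$ and $h=0$. Put
\[
Y=[0,1]^{d-1},\qquad\Pi=Y\times[-1,0],
\]
and consider the disks in $H$ given by
\[
A_2=[1,6]\times[\tfrac13,\tfrac23]^{d-2},\qquad A_3=[1,3]\times[\tfrac14,\tfrac34]^{d-2},\qquad\delta=A_2\cap\{y_1\ge3\},
\]
intersected with $N$ in the case of the box.

Take three copies $1_+,2_+,3_+$ of $N_+$ and three copies $1_-,2_-,3_-$ of the closure of $N_-\setminus\Pi$. Over a point of $H\setminus Y$, glue $i_-$ to $j_+$, where $j$ is obtained from $i$ by first applying the transposition $(1\,3)$ if the point is in $A_3$, and then $(1\,2)$ if it is in $A_2$. Taking the closure of these identifications gives a $3$-fold branched cover of $N\setminus\inte\Pi$, the {\em model}. We need two of its features.
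\begin{itemize}
\item[(M1)] The sheets $1_-$ and $2_+$ meet exactly over $\delta$.
\item[(M2)] Over a vertical line with $y\notin Y$ and $y_1<3$, a descending path starting in $2_+\cup2_-$ stays in $2_+\cup2_-\cup3_-$.
\end{itemize}

We say that $F$ is {\em prepared} if $F_p^{-1}(\inte\Pi)$ is connected for all $p$, and if some neighborhood of $1_-\cup2_-\cup3_-\cup2_+$ in the model is identified with a subset of $M$ which is open in $F_p^{-1}(N\setminus\inte\Pi)$, on which $F_p$ is the projection, and near which $F$ is constant.

\subsection*{Proof of Propositions \ref{remove} and \ref{remove-ball}}
We proceed in five steps. Conditions involving the marks and the sets $Q$, $O$ and $J$ are to be ignored in the case of Proposition \ref{remove-ball}. All choices are made over a compact neighborhood of $P$ in $\BR^n$, where $n=2k+1$, which we also denote by $P$.
\medskip

\noindent{\bf Step 1. Preparing the family.}
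Consider first Proposition \ref{remove}. A finite set does not disconnect $M$. Joining the points of a regular fibre by paths, and using compactness of the parameter space, we see that for any marked positive family the complement of a small enough ball about the image of $x_1$ has connected preimage for all parameters. The same is then true for every connected open set containing that complement.

Choose such a ball for $G$. After a deformation, $F$ has the form $\sigma G$ over a neighborhood of $Q$, with the bubble inserted in the interior of a ball $O\subset M$ such that $x_1\in\D O$ and $G$ maps $O$ by a constant embedding onto a subset $O'$ of the chosen ball. Next choose such a ball for $F$, inside the first one and so small that $F$ is constant on the normal domain over it containing $x_1$. In it take a small ball, disjoint from $O'$, over which this normal domain consists of three unbranched sheets. Choose coordinates on $\BS^d$ in which the closed complement of this last ball is $\Pi$.

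Any two of the three sheets are linked within the normal domain. So two constant finger moves, which come out of $\Pi$ and sweep $A_3$ and then $A_2$, produce the model. Now $F$ is prepared, and over $Q$ the preimage under $G$ of the simply connected set $\inte\Pi\setminus O'$ is connected. Let $J$ be an arc in the constant normal domain, over $\Pi$, which joins $2_-$ to $x_1$ and otherwise misses $O$ and the branch set. We adjust the coordinates in $\Pi$ so that $J$ is a sheet over a horizontal segment, and so that $O'$ and the image of the slit are convex. We may assume that all marks lie over $\inte\Pi$.

For Proposition \ref{remove-ball}, insert a product collar. It consists of $D$ sheets, with the first cross-glued to each of the others along disjoint strips. Choose coordinates so that the collar contains a neighborhood of $N\setminus\inte\Pi$, and so that outside $\Pi$ the strip joining sheets $1$ and $2$ is $A_2$, while the other strips run vertically from the top of $N$ to the middle of the top of $\Pi$. A finger move starting on the strip of sheets $1$ and $3$ inside $\Pi$, and sweeping $A_3$, makes $F$ prepared.

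In both cases put
\[
\Xi=P\times\bigl(2_+\cup2_-\cup J\cup\{x_1,\dots,x_m\}\bigr)\ \cup\ Q\times O.
\]
The deformations in Steps 2--4 will be supported off $\Xi$ and off $\D M$, and will keep the local degrees at most $C$.
\medskip

\noindent{\bf Step 2. Linking many sheets to $1_-$.}
Apply Lemma \ref{lines} with $X$ a point in the interior of $N_-\setminus\Pi$, keeping $\Xi$ and the three lower sheets fixed. Then all but $C_1$ of the $D$ lifts of this point are unbranched, where $C_1=C_1(d,k,C)$. By compactness there is a closed ball about the point over which, locally in $p$, there are $D-C_1$ unbranched sheets. After a change of coordinates supported in the interior of $N_-\setminus\Pi$, which does not affect the model, this ball is
\[
\Sigma=[-2,2]^{d-1}\times[-3,-2].
\]
Write $\Sigma_0=\Sigma\cap\{y_1<-1\}$ and $\Sigma_1=\Sigma\cap\{y_1\ge-1\}$. Now apply Lemma \ref{tilt}. Let $L$ be a number, depending only on $d,k,m,C$, to be fixed in Step 3, and assume that $D>3(L+C_1+1)$.

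Fix $p$, and a generic point on the face $y_1=0$ of $\Pi$. By (B5), the graph of links in $\Pi$ on its fibre is connected. If $p\in Q$, we use instead the links of $G_p$ in $\Pi\setminus O'$, which are links of $F_p$ whose lifts miss $O$. Three vertices of the graph lie on $1_-$, $2_-$ and $3_-$. Choose a spanning forest rooted at them. One of its trees contains a subtree consisting of the root and $L+C_1$ other vertices. The three roots are permuted transitively by loops in $\Pi$ running close to $\D\Pi$. After preceding all the links by such a loop, we may therefore assume that the root lies on $1_-$.

Prolong these links along a common generic path which leaves $\Pi$, runs in $[-2,2]^{d-1}\times(-3,0)$ with $y_1\le0$, misses $\Sigma_1$, and ends in the interior of $\Sigma_0$. Perturb them to be disjoint except at their common end point. We obtain a system of links whose lifts miss $\Xi$ and $3_-$, and which can be chosen to miss any given lifted links as well. At least $L$ of the sheets which it joins to $1_-$ extend to unbranched sheets over $\Sigma$. We call $L$ of these its {\em wires}. All this persists for nearby parameters.

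Apply Lemma \ref{select}. Outside $\Pi$ the arcs do not depend on $p$, and we may take those of different systems to be disjoint there. Perform the finger moves of all the systems, stopping just before the end points, and cutting them off inside the sets $U_\alpha$. We obtain an open cover $(V_\alpha)$ of $P$ and disjoint small balls $B_\alpha\subset\Sigma_0$ such that, for $p\in V_\alpha$, the sheets of the system $\alpha$ are cross-glued over $B_\alpha$ along fixed disjoint half-disks, in the pattern of a tree. The monodromy on these sheets is the full symmetric group. By (B5) we conclude:

\begin{itemize}
\item[(W)] {\em Any two among $1_-$ and the $L$ wires of the system $\alpha$ are linked by an arc in the closure of $\Sigma_0$ which starts at any prescribed interior point of the face $\Sigma\cap\{y_1=-1\}$, and which is a link for all $p\in V_\alpha$.}
\end{itemize}
Any finite number of such arcs can be taken disjoint. Over $\Sigma_1$ the wires and $1_-$ are still unbranched sheets.
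\medskip

\noindent{\bf Step 3. Diverting the ascending paths.}
Apply Lemma \ref{lines} again, now with $X=Y\times[-2,0]$, keeping $\Xi$ and $3_-$ fixed. If $\Omega$ is small, then for each $p$ the branch points in $\Omega$ over $X$ lie in at most $m+2$ normal domains of degree at most $3$ over convex sets. Namely, there is one for each mark, one for the slit in $O$, and one over a neighborhood of $A_3\cap\Pi$. The deformation is small and does not affect (W).

For $y\in Y$, call a lift of $\{y\}\times[-2,0]$ under $F_p$ {\em safe} if it misses the branch set and $\Xi$. By (B1) and the choice of coordinates, all but $L_0$ of the $D$ lifts are safe, where $L_0=L_0(d,k,m,C)$ does not depend on $L$. A safe lift stays safe for nearby $(p,y)$. We set $L=7^{n+d}(L_0+1)$.

Write $y=(y_1,y')$. Cover $P\times[0,1]^{d-2}$ by the cubes $\omega=\omega_P\times\omega'$ of a fine grid in the variables $(p,y')$, and write $2\omega$ and $3\omega$ for their concentric dilates. Let $0=c_0<\dots<c_r=1$ be a fine subdivision. For each $\omega$, choose $\alpha$ with $3\omega_P\cap P\subset V_\alpha$, and choose $L_0+1$ wires of the system $\alpha$. By the choice of $L$ we can do this greedily, so that two cubes whose triple dilates meet use different wires. If the grid and the subdivision are fine enough, then for each $i=1,\dots,r$ one of the wires of $\omega$, say $w_i$, continues to a safe lift whenever $(p,y')\in2\omega$, $y\in Y$ and $c_{i-1}\le y_1\le c_i$.

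For each $\omega$ we now cross-glue sheets along horizontal disks in $\Sigma_1$. From the lowest to the highest, these {\em switches} are the following.
\begin{itemize}
\item The {\em entry switch} joins $1_-$ and $w_r$ over $[-1,\frac32]\times2\omega'$.
\item For $i=r-1,\dots,1$, in this order, a switch joins $w_{i+1}$ and $w_i$ over $[-1,c_i]\times3\omega'$. It is omitted if $w_{i+1}=w_i$.
\end{itemize}
All switches of all cubes are placed at different heights. Each disk reaches the face $y_1=-1$, so by (W) the switches are realized by finger moves with disjoint supports. We cut off the entry switch so that it is complete for $p\in\omega_P$ and absent outside $2\omega_P$. We cut off the others so that they are complete for $p\in2\omega_P$ and absent outside $3\omega_P$.

Let $Y^+=[-\frac52,\frac52]^{d-1}$. We claim that now:
\begin{itemize}
\item[($*$)] {\em An ascending path over a vertical line with $y\in Y^+$, which starts on $1_-$ at height $-\frac72$, does not meet $\Xi$ at any height $h\le1$.}
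\end{itemize}
For $y\notin Y$ this follows from (M2), since the marks, $J$ and the slit in $O$ lie over $\Pi$. Let $y\in Y$. The path stays on $1_-$ until it takes an entry switch. It may or may not take a switch whose rim it hits, but some entry switch contains $y$ in its interior, so it does take one, say that of $\omega$. Then $(p,y')\in2\omega$, and the path is on $w_r$. For this $(p,y')$, no switch of another cube involves the wires of $\omega$. The path therefore moves from $w_r$ to $w_{r-1}$, and so on, and leaves $\Sigma$ on a wire $w_i$ with $c_{i-1}\le y_1\le c_i$. From there it follows a safe lift up to $H$. Above $H$, the set $\Xi$ consists of entire unbranched sheets, which the path cannot enter. This proves ($*$).
\medskip

\noindent{\bf Step 4. Pushing upwards.}
We construct a function $\chi$ with values in $[0,1]$ on the part of $P\times M$ over $[-3,3]^{d-1}\times[-4,1]$. It will be non-decreasing along ascending paths, equal to $1$ at the starting points in ($*$), and equal to $0$ near $\Xi$ and near $|y|_\infty=3$.

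Fix $p$ and $y\in Y^+$. The preimage of $\{y\}\times[-4,1]$ is a finite graph. The points reached by ascending from the starting point form a subgraph which misses $\Xi$, and which other edges can only enter from below. Take the function which is $1$ near this subgraph, increases from $0$ to $1$ on a short piece of each entering edge, and is $0$ elsewhere. It is locally a non-decreasing function of $h$, and the same local formulas extend it to the graphs for nearby $(p,y)$. Take its minimum with a cut-off function of $(p,y)$ which is $1$ near the given point. The maximum of finitely many such functions is the desired $\chi$.

Let $\varphi$ be a homeomorphism of $[-4,1]$ with $\varphi(h)\ge h$ and $\varphi(-\frac72)>0$. Deform $F$ by keeping its horizontal part and replacing its height $h$ by
\[
\min\bigl(\varphi(h),\ h+5\min(t,\chi)\bigr),\qquad t\in[0,1].
\]
This function has positive derivative along ascending paths, so the maps are positive. The local degree at a point is the number of lifts of the vertical line through it, and so it does not change.

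At time $1$, let $S_-$ be the set of points of $1_-$ which lie below the old height $-\frac72$ if $y\in Y^+$, and whose new height is at most $0$. This part of $1_-$ was not touched by the finger moves or by the perturbation in Step 3. The starting points in ($*$) now lie above $H$, and no height has decreased. Hence $S_-$ is a sheet over all of $N_-$. By (M1), it meets the sheet $2_+$ over $N_+$ exactly over $\delta$.
\medskip

\noindent{\bf Step 5. Splitting off the bubble.}
The sheet $S_-$ is the region below a graph in $1_-$. After an isotopy of $M$, supported off $\Xi$ and off $\D M$, it does not depend on $p$. The ball $S=S_-\cup2_+$ is a copy of $N$ cut open along the disk $A=\overline{H\setminus\delta}$. Remove $S$ from $M$, and glue together the two exposed copies of $A$. We obtain a manifold $M'$ and a positive family $F'$ on it of degree $D-1$, with local degrees at most $2C$. By construction, $F$ is the cross-gluing of $F'$ with the identity of $N$ along $A$. In particular $M'\cong M$. We now shrink the slit $A$. During this deformation the local degrees are at most $2C+1$.

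In the case of Proposition \ref{remove}, shrink $A$ to a small disk next to the end $y_1=6$ of $\delta$, where $F'$ is constant and unbranched. Then slide this slit through $2_-$ and along $J$ towards $x_1$. We have deformed $F$ to $\sigma F'$. Over $Q$, nothing has touched $O$ since it was chosen, so the same operations deform $G$ to $\sigma G'$ for some family $G'$. Moreover $F'|_Q$ is $G'$ with the bubble in $O$ added, and this is again $\sigma G'$. Thus $F'|_Q$ can be deformed to $G$.

In the case of Proposition \ref{remove-ball}, the disk $A$ meets $\D N$ in a $(d-2)$-disk. Keeping this fixed, shrink $A$ into a collar of $\D N$ over which the family is constant. Now $F'$ is a family of fillings of degree $D-1$ of one boundary map. Apply (B4) to $F'$ over the ball bounded by the collar. This deforms $F$ to a constant family, and the local degrees stay below $D$ provided that $D>2C+1$. Both propositions are proved.\qed

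\section{Lowering the local degree}\label{sec:local}

\begin{prop}\label{lower}
For every $n$ there is $C(n)\ge3$ with the following property. Let $F$ be a positive family on a compact $d$-manifold $M$, with $d+\dim P\le n$, which has local degrees at most $3$ near $\D M$. Then $F$ can be deformed to a family with local degrees at most $C(n)$. The deformation does not increase the largest local degree, and it is supported in any given neighborhood of the set in $P\times M$ where the local degree exceeds $C(n)$.
\end{prop}

We prove this by induction on $n$, together with the next lemma. For $n\le2$ the proposition is vacuous. Call a positive map {\em mild} if it has no totally ramified point.

\begin{lem}\label{mild}
Suppose that Proposition \ref{lower} holds for $n-1$. Then there is $e_0(n)$ such that the following is true for $2\le j\le n$ and $e\ge e_0(n)$. If $b:\BS^{j-1}\to\BS^{j-1}$ is mild of degree $e$, then $b$ has a mild filling, and every family of mild fillings over a polyhedron of dimension less than $n-j$ can be deformed to a constant one through mild fillings.
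\end{lem}
\begin{proof}
Inserting collars shows that restriction to the boundary, from mild fillings to mild boundary maps, has the homotopy lifting property. So the claim only depends on $b$ up to deformation through mild maps, and up to homeomorphisms of the domain and the target.

Suppose that $j\ge3$. We first make $b$ standard. If $j=3$, use (B4) over small disks about the branch values to make $b$ simple, and apply the L\"uroth--Clebsch theorem that simple covers $\BS^2\to\BS^2$ of equal degree are equivalent \cite{BE2}. If $j\ge4$, use the induction hypothesis to make the local degrees of $b$ at most $C(n-1)$. By (B5), some point of a regular fibre is linked to two others. The two finger moves, arranged so that their tips meet along a disk of codimension $2$, create a triple germ. Take it as a mark. Proposition \ref{remove} now deforms $b$ to $\sigma b'$ through mild maps. By Lemma \ref{connected}, applied to the complement of a small ball about the slit, we can deform $b'$ to a standard map. The local degrees stay below $e$, because $b'$ has degree $e-1$.

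A standard map has a filling with local degrees at most $2$: cross-glue $e$ balls along disjoint half-disks. Given a family of mild fillings, insert a product collar, use the induction hypothesis to make its local degrees at most $C(n-1)$, and apply Proposition \ref{remove-ball}.

Suppose now that $j=2$, and take the target to be a square about $0\in\BC$. Let $\CH\subset\BC^{e-1}$ be the open set of polynomials $z^e+a_2z^{e-2}+\dots+a_e$ whose critical values lie in the open square. The scaling $f\mapsto t^ef(z/t)$ contracts it. The totally ramified polynomials $z^e+a_e$ have complex codimension $e-2$, so their complement $\CH_0$ is $(2e-6)$-connected. Fix a labelling of the sheets at infinity and of the sheets of $b$. By Riemann's existence theorem, each filling of $b$ has the same branch values and monodromy as a unique element of $\CH$; see \cite[Chapter 5]{LZ}.

Given $f\in\CH_0$ and small disjoint disks about its critical values, let $\CO$ be the set of polynomials whose critical values lie in the interiors of these disks and which have the monodromy of $f$ outside them. These sets are open and lie in $\CH_0$. They form a basis, because the map assigning to a polynomial its critical values is proper. In particular, a family of mild fillings defines a continuous map to $\CH_0$.

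The space of fillings lying over such a set $\CO$ is non-empty and contractible. Indeed, the parts of these fillings over the complement of the disks are canonically identified with one another. By isotopy extension and the Alexander trick for homeomorphisms, any family can be deformed to be constant there. The remaining parts are disks, to which (B4) applies.

If $2e-6\ge n$, the map to $\CH_0$ defined by our family extends over the cone on the parameter space. Choose a sequence of covers of $\CH_0$ by basic sets, each a star refinement of the next, and a fine triangulation of the cone. By induction over its skeleta, extend the family so that over each simplex it lies over a single basic set. This is the required deformation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Assume the proposition for $n-1$, and let $C(n)=\max(3,e_0(n))$. Suppose that the largest local degree is $e>C(n)$. Triangulate $P\times M$ so that $\bar F$ is linear on simplices. The points of local degree $e$ form a subcomplex $X$. It suffices to lower the dimension of $X$ by a deformation supported near $X$ which keeps the local degrees at most $e$.

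Let $\Delta$ be a simplex of $X$ of top dimension, with barycenter $v$, and let $d-j$ be the dimension of its fibres over $P$. Then $j\ge2$. Through $\bar F(v)$ choose a small linear slice $R\times B$ transverse to $\bar F(\Delta)$. Here $B$ is a $j$-dimensional cube in the target, and $R\subset P$ is a cone transverse to the projection of $\Delta$, much smaller than $B$. Let $R_0$ be the base of the cone $R$, and let $Z$ be the component of $\bar F^{-1}(R\times B)$ containing $v$.

Divide out the translations in (B2). This identifies $Z$ with a neighborhood of the origin in $R\times\BR^j$, and $\bar F|_Z$ with a homogeneous positive family $G$ of $j$-dimensional maps. Its local degrees are those of $F$, so they are less than $e$ except at $v$. The fibre of $Z\to R$ over the apex is a ball. Near each boundary point of this ball, by (B2) again, $|G|_\infty$ increases linearly in the radial direction of that point for all nearby parameters. So the boundaries of the fibres are locally graphs, and $Z\to R$ is a bundle of balls, which we trivialize.

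Thus $G$ is a family of fillings of degree $e$ over $R$. It is mild over $R_0$, its boundary maps are all mild, and $\dim R_0<n-j$. By Lemma \ref{mild} and the homotopy lifting property noted in its proof, there is a family $G'$ of mild fillings over $R$ which agrees with $G$ over $R_0$ and on the boundary spheres. By (B4), there is a deformation $G^t$ from $G$ to $G'$ relative to these sets.

The join $\D\Delta*Z$ is a thin neighborhood of the interior of $\Delta$, and on it $\bar F$ is the join of $\bar F|_{\D\Delta}$ and $\bar G$. Replace it there by the join of $\bar F|_{\D\Delta}$ and $\bar G'$. The new map commutes with the projection to $P$, which is linear on the segments of the join. It agrees with $\bar F$ on the frontier of the join, and defines a positive family. Its local degrees on the join are those of $G'$, except on $\D\Delta$, where they have not changed. It is reached by a deformation: on the join of $\D\Delta\times\{1\}$ with $Z\times[0,1]$ use the join of $\bar F|_{\D\Delta}$ with the family $G^t$, and elsewhere use $F$.

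If the slices are small, we can treat all top-dimensional simplices of $X$ simultaneously. This lowers the dimension of $X$.
\end{proof}

\section{The main theorem and its applications}\label{sec:proof}

We first prove the version of Theorem \ref{main} with marks.

\begin{prop}\label{marked}
If $D$ is large enough in terms of $d$, $k$ and $m$, then the inclusion of the marked positive maps $M\to\BS^d$ of degree $D$ into all marked maps of degree $D$ is $k$-connected.
\end{prop}
\begin{proof}
We may assume that $k\ge1$. Let $D\ge D_1$, where $D_1$ is the constant in Proposition \ref{remove} for $C=C(d+k)$. The deformation in Proposition \ref{lower} does not touch the marks, nor a bubble over $Q$. So, leaving aside the bound on the local degrees, Proposition \ref{remove} applies to all marked positive families of degree at least $D$ with at most $k$ parameters.

Let $i\le k$, and let $F$ be a marked positive family of degree $D$ over $Q=\BS^{i-1}$ which extends to a marked family over the disk. By Proposition \ref{stable}, some $\sigma^rF$ extends to a marked positive family over the disk. If $r\ge1$, then Proposition \ref{remove}, with $G=\sigma^{r-1}F$, shows that $\sigma^{r-1}F$ extends as well. Hence so does $F$. The inclusion is therefore injective on $\pi_{i-1}$.

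Now let $F$ be any marked family of degree $D$ over a polyhedron of dimension at most $k$. By Proposition \ref{stable}, some $\sigma^rF$ is homotopic to a positive family. Applying Proposition \ref{remove} $r$ times, we deform this family to $\sigma^rF'$ with $F'$ positive. Since $\sigma$ is a homotopy equivalence, $F$ is freely homotopic to $F'$.

The space of marked maps of degree $D$ is connected by Hopf's theorem. Its homotopy groups are finitely generated, by obstruction theory and Serre's theorem on the homotopy groups of spheres. Apply the last paragraph to a wedge of circles representing generators of $\pi_1$. The image of the fundamental group then contains a conjugate of the whole group, so the inclusion is surjective on $\pi_1$. Given this, surjectivity on free homotopy classes of spheres implies surjectivity on $\pi_i$ for $i\le k$.
\end{proof}

\begin{named}{Theorem \ref{main}}
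For all $d\ge 3$ and $k\ge 0$ there is $D_0=D_0(d,k)$ with the following property. If $M$ is a closed, connected and oriented PL $d$-manifold and $D\ge D_0$, then the natural map $\Br_D(M,\BS^d)\to\Map_D(M,\BS^d)$ is $k$-connected.
\end{named}
\begin{proof}
Choose $D_0\ge3$ so that Proposition \ref{marked} holds for all $m\le2^k$. Let $P$ be a cube of dimension at most $k$, and let $F$ be a family of degree $D$ over $P$ which is positive over $\D P$. By PL approximation, it suffices to find a homotopy from $F$ to a positive family which is a deformation over $\D P$.

We first create marks, locally in $p$. Over $\D P$, apply Lemma \ref{tilt}. By (B5), each $F_p$ has a regular fibre in which one point is linked to two others. Apply Lemma \ref{select} to these pairs of links, and perform the finger moves so that the two tips meet along a $(d-2)$-disk. The monodromy about this disk is a $3$-cycle, so we have created a triple germ. Extend the deformation to a homotopy over $P$ which makes $F$ a product in a collar of $\D P$. Over the rest of $P$ there is no positivity to preserve, and we insert triple germs by homotopies supported near distinct points of $M$, away from the germs already present.

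We now have a finite open cover of $P$ and, over each of its members, a family of embeddings of a ball in $M$ along which $F$ is one fixed triple germ. For each $p$ these balls are disjoint. Subdivide $P$ into small cubes, and assign to each top-dimensional cube one such moving mark which is defined near it. Assign to each face the marks of all the top-dimensional cubes containing it. Every face has between $1$ and $2^k$ marks.

We make $F$ positive over the faces by induction on their dimension, keeping each mark over the cubes to which it is assigned. Over a given face, isotopy extension provides a family of homeomorphisms of $M$ which makes its marks stationary. Proposition \ref{marked} then gives a homotopy, relative to the boundary of the face and to its marks, to a positive family. Undo the homeomorphisms, and extend the homotopy over the larger faces. This is possible since their marks are among those of the given face. At the end $F$ is positive over $P$.
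\end{proof}

\begin{proof}[Proof of Corollary \ref{kor-qr}]
Smooth triangulations identify $M$ and $\BS^d$ with PL manifolds by bilipschitz maps. The groups $\pi_i(\Map_D(M,\BS^d))$ are finitely generated. So, by Theorem \ref{main}, there is a positive family over a finite wedge of spheres which maps onto all of them for $i\le k$. By (B3), its members are $K$-quasiregular for a single $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kor-bundle}]
Triangulate the base. The bundle is trivial over each simplex, so Theorem \ref{main} allows us to make the map positive on the fibres over one simplex at a time, in order of increasing dimension and relative to the boundary.
\end{proof}

\end{document}
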